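\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3.5cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Pin}{\mathrm{Pin}}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{introresult}{Main results}
\newtheorem*{mainconventions}{Main conventions}

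\title{Anosov flows with no Birkhoff section of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fried asked whether every transitive Anosov flow on a closed $3$-manifold has a Birkhoff section of genus one. We show that the answer is no, even for flows with an orientable stable bundle. The obstructions are two invariants of almost equivalence with values in $\Z/2$, which are not determined by the orientability of the invariant bundles. One is an Arf invariant, and the other prescribes the parity of the genus of every orientable Birkhoff section. Our examples lie on non-orientable manifolds, and both invariants vanish on orientable ones.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Away from finitely many closed orbits, a transitive Anosov flow on a closed $3$-manifold is the suspension of a pseudo-Anosov map. This is a theorem of Fried~\cite{Fried}, who then asked whether the surface carrying this map can always be chosen of genus one (see also~\cite[Question~1]{Dehornoy}). Christy and Ghys raised the wider problem of deciding when two Anosov flows become equivalent after some closed orbits are removed~\cite[Problem~3.54]{Kirby}. Transitivity and the orientability of the invariant bundles are preserved by this relation~\cite{DS}. To our knowledge, no other invariant of it was known.

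The existing results go in the positive direction, and assume that both invariant bundles are orientable. Minakawa proved that the corresponding suspensions of torus maps form a single class~\cite{DS}. Tsang found genus one sections for flows with a return map of Penner type~\cite{TsangExamples} and for transitive flows on graph manifolds~\cite{TsangGraph}. Barthelm\'e, Salmoiraghi and Tsang recently showed that every such transitive flow can be turned into a suspension if one more surgery operation is allowed~\cite{BST}. Fried himself made no assumption of orientability, as Tsang points out in~\cite{TsangExamples}. We study his question in that generality.

\begin{introresult}
There is a smooth transitive Anosov flow, whose stable bundle is orientable, that has no Birkhoff section of genus zero or one. Its invariant bundles have the same orientability as those of a suspension, but no surgery along closed orbits turns it into a suspension. It is detected by one of two new invariants, which split each of the three orientation types that occur on non-orientable manifolds into at least two classes.
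\end{introresult}

The precise statements are Theorems~\ref{thmA}, \ref{thmB}, \ref{thmC} and Corollary~\ref{corD} below. They answer Fried's question as it was posed. They do not decide its modern form, the Christy--Fried--Ghys conjecture~\cite[Conjecture~1.1]{BST}, in which both bundles are assumed orientable. Our invariants vanish in that case. We also do not prove that they are complete.

Reading a bordism class on the zero set of a section is a classical technique, for which we follow Kirby and Taylor~\cite{KT}; see also Koschorke~\cite{Koschorke}. Arf invariants of framed Birkhoff sections come up in~\cite[Section~7]{BST}, for Reeb flows on oriented manifolds. Ours is carried by a closed surface dual to the first Stiefel--Whitney class.

\paragraph{Almost equivalence.} Let $\phi$ be an Anosov flow on a closed $3$-manifold $M$, with strong stable and unstable line bundles $E^s$ and $E^u$. Two such flows $\phi_1,\phi_2$ are \textbf{almost equivalent} if there are finite unions $C_i\subset M_i$ of closed orbits and a homeomorphism $M_1\setminus C_1\to M_2\setminus C_2$ sending oriented orbits to oriented orbits.

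Since $w_1(M)=w_1(E^s)+w_1(E^u)$, there are five \textbf{orientation types}. If $M$ is orientable, the two bundles are both orientable or both non-orientable. If $M$ is not orientable, we say that $\phi$ is
\begin{itemize}
\item of \textbf{type $s$} if $E^s$ is orientable,
\item of \textbf{type $u$} if $E^u$ is orientable,
\item of \textbf{type $n$} if neither is.
\end{itemize}
The suspension of a hyperbolic torus automorphism of determinant $-1$ is of type $s$ or $u$.

The splitting $TM=\R\oplus E^s\oplus E^u$ gives a spin structure to the zero set of a generic section of $E^s\oplus E^u$. This zero set is a union of circles, and we write $\beta(\phi)\in\Z/2$ for its spin bordism class. In types $s$ and $u$, the zero set of a generic section of the non-orientable line bundle is a spin surface, and we write $\alpha(\phi)\in\Z/2$ for its Arf invariant. Details are given in Section~\ref{sec:invariants}.

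\begin{introtheorem}\label{thmA}
Two almost equivalent transitive Anosov flows have the same orientation type and the same invariant $\beta$. In types $s$ and $u$, they also have the same invariant $\alpha$.
\end{introtheorem}

\paragraph{Birkhoff sections.} A \textbf{Birkhoff section} of $\phi$ is a compact connected surface $S$, smoothly immersed in $M$, such that:
\begin{itemize}
\item each component of $\partial S$ covers a closed orbit,
\item the interior of $S$ is embedded in the complement of these orbits and is transverse to $\phi$,
\item every orbit segment of some fixed length meets $S$.
\end{itemize}
We do not require $S$ to be orientable. We write $\hat S$ for the closed surface obtained by collapsing each boundary component to a point. In Section~\ref{sec:genus} we read $\beta$ on a Birkhoff section.

\begin{introtheorem}\label{thmB}
Let $\phi$ be a transitive Anosov flow on a non-orientable manifold. If $S$ is an orientable Birkhoff section of genus $g$, then $g\equiv\beta(\phi)+1\pmod 2$. In types $s$ and $u$, the genus $g$ is always odd.
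\end{introtheorem}

So although a flow has many Birkhoff sections, the parity of their genus cannot be changed, even by surgery along closed orbits.

\paragraph{Realization.} Suspensions have $\alpha=1$ and $\beta=0$. The other values are obtained in Section~\ref{sec:examples}.

\begin{introtheorem}\label{thmC}
In each of the types $s$ and $u$, both values of $\alpha$ are taken by smooth transitive Anosov flows. In type $n$, so are both values of $\beta$.
\end{introtheorem}

\begin{introcorollary}\label{corD}
\leavevmode
\begin{enumerate}
\item There is a transitive Anosov flow of type $s$ that is not almost equivalent to the suspension of any hyperbolic torus map. All its Birkhoff sections satisfy $\chi(\hat S)<0$, and the orientable ones have odd genus at least $3$.
\item There is a transitive Anosov flow whose orientable Birkhoff sections all have even genus.
\item Transitive Anosov flows in dimension three fall into at least eight almost equivalence classes.
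\end{enumerate}
\end{introcorollary}

It is natural to ask whether there are exactly eight.

\paragraph{Example on a sphere.} All the flows we need come from the map
\[
z\longmapsto\begin{pmatrix}1&2\\2&3\end{pmatrix}z+\begin{pmatrix}1/2\\0\end{pmatrix}
\]
of the torus $\T^2=\R^2/\Z^2$. It reverses the orientation and descends to the sphere $\T^2/\pm1$, where it exchanges the four cone points in pairs. A surgery along the two singular orbits of its suspension gives an Anosov flow with $\beta=1$. The same construction on a branched double cover of genus one gives a flow with $\beta=0$. Orienting the stable bundle of this second flow, by passing to a double cover, gives the flow of Corollary~\ref{corD}(1).

\setcounter{introtheorem}{0}

\section{Two invariants of almost equivalence}\label{sec:invariants}

\begin{mainconventions}
Anosov flows are smooth and live on closed connected $3$-manifolds, which need not be orientable. The bundles $E^s$ and $E^u$ are only continuous, and we replace them by smooth approximations when we speak of transverse sections. We use the following bordism groups~\cite{Stong,KT}:
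\[
\Omega_1^{\Spin}\cong\Omega_2^{\Spin}\cong\Omega_2^{\Pin^+}\cong\Z/2,\qquad \Omega_3^{\Spin^c}=0 .
\]
The first two are generated by the circle and the torus with their translation-invariant framings, and the second isomorphism with $\Z/2$ is the Arf invariant.
\end{mainconventions}

We first define $\alpha$ and $\beta$ for manifolds with a structure on the tangent bundle, and see how they behave under cutting and pasting. We then check that an orbit equivalence, although only continuous, preserves the structure given by an Anosov flow. Theorem~\ref{thmA} follows from these two facts.

\subsection{Zero sets of sections}

A \textbf{spin identification} $V\sim W$ between two vector bundles is an orientation and a spin structure on the virtual bundle $V-W$. A stable isomorphism determines one. Spin identifications can be composed, and a common summand can be cancelled. Two of them with the same orientation differ by a class in $H^1(\,\cdot\,;\Z/2)$.

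\begin{definition}
Let $k\in\{1,2\}$. A \textbf{$k$-structure} on a compact manifold $M$ is a vector bundle $\xi$ of rank $k$ together with a spin identification $TM\sim\xi$.
\end{definition}

A $k$-structure restricts to the boundary, so there is a notion of bordism. A $1$-structure is the same thing as a $\Pin^+$ structure~\cite{KT}. A $2$-structure with $\xi$ oriented is the same thing as a $\Spin^c$ structure.

Let $\sigma$ be a section of $\xi$ transverse to the zero section, and let $Z$ be its zero set. The derivative of $\sigma$ identifies the normal bundle of $Z$ with $\xi$. Along $Z$ we thus have
\[
TZ\oplus\xi\cong TM\sim\xi ,
\]
and cancelling $\xi$ gives a spin structure on $Z$.

\begin{definition}
Let $M$ be a closed $3$-manifold with a $k$-structure. We set $\alpha(M)=[Z]\in\Omega_2^{\Spin}$ if $k=1$, and $\beta(M)=[Z]\in\Omega_1^{\Spin}$ if $k=2$.
\end{definition}

Passing to the opposite spin identification replaces $[Z]$ by $-[Z]=[Z]$, so we can ignore signs.

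\begin{lemma}\label{lem:basic}
Write $I$ for $\alpha$ or $\beta$.
\begin{enumerate}
\item $I(M)$ does not depend on $\sigma$. It is additive under disjoint union and invariant under bordism of $k$-structures.
\item If $M$ is orientable, then $I(M)=0$.
\item Suppose that $M_1=N\cup V_1$ and $M_2=N\cup V_2$, with $\partial V_i=\partial N$, carry $k$-structures that are isomorphic over $N$. Then $Y=V_1\cup_{\partial N}V_2$ inherits a $k$-structure, and $I(M_1)+I(M_2)=I(Y)$.
\item If moreover each component of $V_1$ and of $V_2$ is orientable and has connected boundary, then $I(M_1)=I(M_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Transverse sections on the boundary of a bordism extend to a transverse section on the bordism, whose zero set is a spin bordism. Applied to $M\times[0,1]$, this also gives the independence of $\sigma$.

If $M$ is orientable, so is $\xi$. For $k=1$ there is then a section without zeros. For $k=2$, an orientation of $\xi$ turns the structure into a $\Spin^c$ structure, which bounds since $\Omega_3^{\Spin^c}=0$.

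For the third point, glue $M_1\times[0,1]$ to $M_2\times[0,1]$ along $N\times\{1\}$, using the opposite structure on the second piece. The boundary of the resulting $4$-manifold is the disjoint union of $M_1$, $M_2$ and $Y$.

In the last case, each component of $Y$ is a union of two orientable manifolds along a connected surface. So $Y$ is orientable and $I(Y)=0$.
\end{proof}

\subsection{The invariants of a flow}

A nowhere vanishing vector field $v$ on a $3$-manifold $M$ gives an isomorphism $TM\cong\R\oplus\xi$, where $\xi=TM/\R v$. This is a $2$-structure, whose isomorphism class depends only on the homotopy class of $v$. For $M$ closed, we write $\beta(v)$ for its invariant.

\begin{definition}
Let $\phi$ be an Anosov flow. We define $\beta(\phi)$ as the invariant of its generator, for which $\xi=E^s\oplus E^u$. If $\phi$ is of type $s$, an orientation of $E^s$ gives $TM\cong\R^2\oplus E^u$, and we define $\alpha(\phi)$ as the invariant of this $1$-structure. If $\phi$ is of type $u$, we define $\alpha(\phi)$ as the invariant of the reversed flow.
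\end{definition}

The other orientation of $E^s$ gives the opposite structure, hence the same value of $\alpha$. In types $s$ and $u$ the bundle $E^s\oplus E^u$ has a section without zeros, so that $\beta(\phi)=0$.

\begin{example}\label{ex:suspension}
Let $\phi$ be the suspension of an orientation-reversing hyperbolic affine map of $\T^2$. The non-orientable one among $E^s$ and $E^u$ is the pullback of the M\"obius bundle over the base circle. So it has a section, constant on each fiber, whose zero set is a single fiber. Along this fiber, all the identifications above are invariant under translation. Hence $\alpha(\phi)=1$.
\end{example}

\subsection{Invariance under almost equivalence}

Let $\phi_1,\phi_2$ be transitive Anosov flows and let $h\colon U_1\to U_2$ be an almost equivalence, where $U_i=M_i\setminus C_i$. Let $V_i$ be a thin closed tubular neighbourhood of $C_i$, and let $N_i$ be the closure of its complement.

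\begin{lemma}\label{lem:foliations}
The map $h$ preserves the weak stable foliations and the weak unstable foliations.
\end{lemma}

\begin{proof}
Let $\gamma\subset U_1$ be a closed orbit. Its weak stable leaf is the union of the orbits that converge to $\gamma$ in the future. So $h$ maps this leaf onto the weak stable leaf of $h(\gamma)$.

Take a foliation box in $U_1$ whose image lies in a foliation box in $U_2$. A plaque that meets a closed orbit is connected and is mapped into a countable union of plaques, hence into one plaque. Such plaques are dense, because the closed orbits of $\phi_1$ are dense. By continuity, every plaque is mapped into a plaque. The same argument applies to $h^{-1}$ and to the unstable foliations.
\end{proof}

\begin{lemma}\label{lem:structure}
There are a diffeomorphism $g\colon N_1\to N_2$ and isomorphisms $E_1^s\cong g^*E_2^s$ and $E_1^u\cong g^*E_2^u$, under which $g$ carries the spin identification $TN_1\sim E_1^s\oplus E_1^u$ given by $\phi_1$ to the one given by $\phi_2$.
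\end{lemma}

\begin{proof}
The two half-lines of $E^u$ at a point $p$ correspond to the two sides of the weak stable plaque of $p$, and symmetrically for $E^s$. By Lemma~\ref{lem:foliations}, the map $h$ thus induces isomorphisms $E_1^s\cong h^*E_2^s$ and $E_1^u\cong h^*E_2^u$. We use them to identify the bundles $\R\oplus E^s_i\oplus E^u_i$ with a single bundle $E$ over $U_1$.

Call \emph{gauge} a continuous map $(p,q)\mapsto c_p(q)\in E_p$, defined near the diagonal of $U_1\times U_1$, that vanishes only on the diagonal. We identify two gauges that agree near the diagonal. The flow $\phi_1$ has a standard gauge $c^1$, given by the components of $\exp_p^{-1}(q)$. The standard gauge $c^2$ of $\phi_2$ pulls back to a gauge $h^*c^2$. We claim that $c^1$ and $h^*c^2$ are homotopic through gauges.

Say that a gauge is \emph{adapted} if, for $q$ near $p$:
\begin{itemize}
\item the $E^u$-component of $c_p(q)$ vanishes if $q$ is on the weak stable plaque of $p$, and otherwise points to the side of this plaque that contains $q$,
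\item the same holds with the roles of stable and unstable exchanged,
\item if $q$ is on both plaques, that is on the local orbit of $p$, the $\R$-component has the sign of the time from $p$ to $q$.
\end{itemize}
Adapted gauges form a convex set, and the pullback by $h$ of a gauge adapted to $\phi_2$ is adapted to $\phi_1$. So it suffices to deform each standard gauge into an adapted one. In the coordinates $(t,s,u)$ given by $\exp_p^{-1}$, the two plaques of $p$ are graphs $u=a_p(t,s)$ and $s=b_p(t,u)$. The functions $a_p$ and $b_p$ depend continuously on $p$ and vanish to first order at the origin, locally uniformly in $p$. Hence $(t,\,s-b_p(t,u),\,u-a_p(t,s))$ is an adapted gauge, and the straight segment joining it to $(t,s,u)$ consists of gauges. This proves the claim.

In dimension three, $h$ is isotopic to a diffeomorphism $g$~\cite{Hamilton,Munkres}. We can arrange that $g(N_1)=N_2$. Indeed each component of the image of $\partial N_1$ is an incompressible surface in a product end of $U_2$, and is therefore isotopic to a level of this product~\cite{Waldhausen,Heil}. We transport the bundle isomorphisms along the isotopy. Then $g^*c^2$ is homotopic to $h^*c^2$, hence to $c^1$.

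Now consider the two linear isomorphisms $TN_1\to E$ given by the splitting of $\phi_1$, and by $dg$ followed by the splitting of $\phi_2$. They are the linearizations of $c^1$ and $g^*c^2$. Restricting gauges to small spheres, we see that they induce fiberwise homotopic maps of sphere bundles. So they differ by an orientation-preserving automorphism of $E$ that is fiberwise homotopic to the identity on the sphere bundle.

The two spin identifications differ by the class of this automorphism in $H^1(N_1;\pi_1(SO))$. Let $SG$ be the space of stable self-maps of degree one of spheres. The class just defined has trivial image in $H^1(N_1;\pi_1(SG))$. Since the $J$-homomorphism $\pi_1(SO)\to\pi_1(SG)=\Z/2$ is an isomorphism, the class is zero.
\end{proof}

\begin{introtheorem}
Two almost equivalent transitive Anosov flows have the same orientation type and the same invariant $\beta$. In types $s$ and $u$, they also have the same invariant $\alpha$.
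\end{introtheorem}

\begin{proof}
The map $\pi_1(N_i)\to\pi_1(M_i)$ is onto, so a bundle over $M_i$ is orientable if and only if its restriction to $N_i$ is. By Lemma~\ref{lem:structure} the orientation types agree. The same lemma shows that the $2$-structures agree over $N_1\cong N_2$. In type $s$ so do the $1$-structures, for matching orientations of the stable bundles. Type $u$ reduces to type $s$ by reversing time.

By Lemma~\ref{lem:basic}(3), it remains to see that the invariants vanish on each component $Y$ of $V_1\cup_gV_2$. If $Y$ is a union of two solid tori, it is orientable and we are done. Otherwise $Y$ is a union of two solid Klein bottles along a Klein bottle $K$.

\emph{The invariant $\beta$.} The line bundles $E^s$ and $E^u$ glue over $Y$. On each solid Klein bottle, exactly one of them is trivial. It is the same one on both sides, since triviality can be tested on $K$. As $K$ is connected, this bundle is trivial on $Y$. So $E^s\oplus E^u$ has a section without zeros, and $\beta(Y)=0$.

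\emph{The invariant $\alpha$.} A Klein bottle contains only one isotopy class of two-sided non-separating simple closed curves. So two meridian discs fit together into a sphere in $Y$, which is dual to $w_1(Y)=w_1(E^u)$. Some transverse section of $E^u$ vanishes exactly on this sphere, and $\alpha(Y)=0$.
\end{proof}

\section{Genus of the Birkhoff sections}\label{sec:genus}

In this section we relate the invariants to Birkhoff sections. We compute $\beta$ for surface bundles and deduce Theorem~\ref{thmB}. Then we show that a section of small genus forces $\alpha=1$.

\subsection{Surface bundles over the circle}

\begin{proposition}\label{prop:bundle}
Let $\Sigma$ be a closed orientable surface of genus $g$, and let $M_f$ be the mapping torus of an orientation-reversing diffeomorphism $f$ of $\Sigma$. If $v$ is a vector field transverse to the fibers, then $\beta(v)\equiv g+1\pmod 2$.
\end{proposition}

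\begin{proof}
Any $\Sigma$-bundle over a spin manifold has a $2$-structure, in which $\xi$ is the tangent bundle of the fibers. The structure defined by $v$ is of this form, for the translation-invariant framing of the base circle.

The value of $\beta$ does not depend on the spin structure of the circle. Indeed, changing it changes the spin structure of exactly those components of $Z$ that have odd degree over the circle. Their number has the parity of the intersection number of $Z$ with a fiber, which is $\chi(\Sigma)$ modulo $2$, hence even. We write $b(f)$ for this common value, for any diffeomorphism $f$.

Let $\iota$ be an orientation-reversing involution of $\Sigma$ without fixed points. The manifolds $M_f$, $M_\iota$ and $M_{(f\iota)^{-1}}$ together bound a $\Sigma$-bundle over a pair of pants. The third one is orientable. By Lemma~\ref{lem:basic}, we get $b(f)=b(\iota)$.

Choose a vector field on $\Sigma/\iota$ with $m$ non-degenerate zeros, so that $m\equiv\chi(\Sigma/\iota)=1-g\pmod 2$. Its lift to $\Sigma$ defines a section of $\xi$ over $M_\iota$, whose zero set consists of $m$ circles. Each of them has a neighbourhood $D^2\times\R/2\Z$ in which the section does not depend on the second coordinate. So each circle carries the translation-invariant framing, and $b(\iota)=m$.
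\end{proof}

\subsection{Parity of the genus}

Let $S$ be a Birkhoff section of $\phi$, and let $\Gamma$ be the union of its boundary orbits. The manifold $M\setminus\Gamma$ is the mapping torus of the first-return map $f\colon\inte(S)\to\inte(S)$, and the flow is transverse to the fibers.

\begin{lemma}\label{lem:binding}
Every orbit $\gamma\subset\Gamma$ has an orientable neighbourhood.
\end{lemma}

\begin{proof}
Let $V$ be a tubular neighbourhood of $\gamma$, and let $c$ be a component of $\partial S$ that covers $\gamma$. The fundamental group of the end of $M\setminus\Gamma$ at $\gamma$ is $\pi_1(\partial V)$. Since this is an end of a mapping torus, the group maps onto $\Z$ with kernel generated by a loop of $\inte(S)$ parallel to $c$.

Suppose that $\partial V$ is a Klein bottle. Its fundamental group has only one epimorphism to $\Z$ up to sign, and the kernel is generated by the meridian of $V$. So $c$ is null-homotopic in $V$, which is impossible since $c$ covers $\gamma$.
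\end{proof}

\begin{introtheorem}
Let $\phi$ be a transitive Anosov flow on a non-orientable manifold. If $S$ is an orientable Birkhoff section of genus $g$, then $g\equiv\beta(\phi)+1\pmod 2$. In types $s$ and $u$, the genus $g$ is always odd.
\end{introtheorem}

\begin{proof}
The manifold $M\setminus\Gamma$ is not orientable, so $f$ reverses the orientation. Isotope $f$ to a diffeomorphism that extends smoothly to $\hat S$, and let $\hat M$ be the mapping torus of the extension. This identifies $M\setminus\Gamma$ with the complement of a link in $\hat M$, respecting the fibrations. On this complement, the generator of $\phi$ and the suspension vector field of $\hat M$ are both positively transverse to the fibers, so they are homotopic.

Let $N\subset M$ be the complement of an open tubular neighbourhood of $\Gamma$. By Lemma~\ref{lem:binding}, the boundary of $N$ is a union of tori. Each component of the closure of $M\setminus N$, or of $\hat M\setminus N$, is obtained by adding a closed curve to a copy of $\T^2\times[0,\infty)$. So it is orientable and has connected boundary. By Lemma~\ref{lem:basic}(4) and Proposition~\ref{prop:bundle}, we have $\beta(\phi)\equiv g+1$. The last statement holds because $\beta=0$ in types $s$ and $u$.
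\end{proof}

\subsection{Sections of small genus}

We use Fried's description of the first-return map~\cite{Fried} (see also~\cite{Shannon}). The traces of the two weak foliations on $\inte(S)$ extend to a pair of transverse measured singular foliations of $\hat S$. Their singularities lie among the collapsed boundary components, where they have at least one prong. The map $f$ extends to a pseudo-Anosov homeomorphism of $\hat S$ with these invariant foliations.

\begin{proposition}\label{prop:small}
Let $\phi$ be a transitive Anosov flow of type $s$ or $u$. If $\phi$ has a Birkhoff section with $\chi(\hat S)\geq0$, then $\hat S$ is a torus and $\alpha(\phi)=1$.
\end{proposition}

\begin{proof}
One of the weak foliations is transversely orientable, hence so is its trace on $\inte(S)$. The numbers of prongs $p_1,\dots,p_r$ at the collapsed boundary components are therefore even. The Euler--Poincar\'e formula $2\chi(\hat S)=\sum_i(2-p_i)$ then gives $\chi(\hat S)=0$ and $p_i=2$ for all $i$.

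So the two measured foliations define a Euclidean structure without singularities on $\hat S$, for which the return map is affine and hyperbolic. A Klein bottle has no such map, since its mapping class group is finite. Thus $\hat S$ is a torus and $\phi$ is almost equivalent to the suspension of a hyperbolic affine map. This map reverses the orientation because $M$ is not orientable. We conclude by Theorem~\ref{thmA} and Example~\ref{ex:suspension}.
\end{proof}

\section{Explicit flows}\label{sec:examples}

It remains to realize the values of the invariants. We first explain how to turn suitable pseudo-Anosov maps into smooth Anosov flows with a known invariant $\beta$. We apply this to one map of the sphere and one map of the torus, and we obtain $\alpha=0$ in a double cover.

\subsection{From a pseudo-Anosov map to an Anosov flow}

The construction is a version of Goodman's surgery~\cite{Goodman}, in the way it is used by Shannon to build smooth models~\cite{Shannon}. We give it in full, since our manifolds are not orientable.

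Let $\Sigma$ be a closed oriented surface with a half-translation structure. This means that outside a non-empty finite set $P$, it has charts $(x,y)$ whose transition maps are $z\mapsto\pm z+\mathrm{const}$, and that each point of $P$ is a cone point of angle $p\pi$ for some $p\geq1$. Such a point has $p$ horizontal prongs. Let $f$ be a homeomorphism of $\Sigma$ that preserves $P$ and is affine in the charts, with $f^*dx=\pm\lambda\,dx$ and $f^*dy=\pm\lambda^{-1}dy$ for some $\lambda>1$.

\begin{definition}
The map $f$ is \textbf{admissible} if it reverses the orientation, if each point of $P$ has an even period $n$, and if $f^n$ permutes the horizontal prongs at this point in a single cycle.
\end{definition}

\begin{proposition}\label{prop:construction}
If a surface of genus $g$ carries an admissible map, then there is a volume-preserving Anosov flow $\phi$ of type $n$ with $\beta(\phi)\equiv g+1\pmod2$.
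\end{proposition}

\begin{proof}
Consider the suspension flow $\partial_t$ on the quotient of $(\Sigma\setminus P)\times\R$ by $(z,t+1)\sim(f(z),t)$. Set $\mu=\log\lambda$. The forms $\omega_1=\lambda^tdx$ and $\omega_2=\lambda^{-t}dy$ are well-defined up to sign, and vanish on the direction of the flow. On the normal bundle of the flow we set
\[
q=\omega_1^2-\omega_2^2,\qquad |\cdot|^2=\omega_1^2+\omega_2^2 .
\]
For a normal vector $w$ transported by the flow, we have
\begin{equation}\label{eq:growth}
\frac{d}{dt}\,q(w)=2\mu\,|w|^2 .
\end{equation}
The flow also preserves the density $|dx\wedge dy\wedge dt|$.

\emph{The ends.} Take a point of $P$, of period $n$ and with $p$ horizontal prongs. The map $f^n$ preserves the orientation, so it rotates these prongs by $r$ steps, and $r$ is prime to $p$. In charts centered at the point, set $X=\lambda^tx$ and $Y=\lambda^{-t}y$, and let $(\rho,\theta)$ be polar coordinates for $(X,Y)$. For $\rho_0$ small, the corresponding end of the mapping torus is
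\[
\{0<\rho\leq\rho_0\}\times\R^2_{(\theta,t)}/\Lambda,\qquad \Lambda=\big\langle(p\pi,0),\,(r\pi,-n)\big\rangle .
\]
Since $r$ is prime to $p$, the lattice $\Lambda$ has a basis of the form $(0,T)$, $(\pi,t_0)$, with $T=pn$. In these coordinates the flow is $\mu X\partial_X-\mu Y\partial_Y+\partial_t$, and
\[
\omega_1=dX-\mu X\,dt,\qquad\omega_2=dY+\mu Y\,dt .
\]
All these objects are invariant under translations in $t$.

Compare this with the quotient of $\R^2\times\R$ by $(X,Y,t)\sim(-X,-Y,t+T/2)$, endowed with the flow and the forms given by the same formulas. It is a smooth solid torus. Its core is a hyperbolic closed orbit, along which $E^s$ and $E^u$ are both non-orientable. The complement of the core corresponds to the lattice with basis $(0,T)$, $(\pi,T/2)$. So we can fill the end smoothly as soon as $t_0\equiv T/2\pmod T$, and we will achieve this by a regluing.

\emph{The regluing.} The locus $\theta\equiv\pi/4\pmod\pi$ is a single annulus $\mathcal A$ in the end, and it is transverse to the flow. We parametrize it by $X=Y=a$, with $0<a\leq a_0=\rho_0/\sqrt2$, and by $t\in\R/T\Z$. Let $\kappa(a)$ be a smooth non-increasing function, equal to a constant $\kappa_0>0$ near $0$ and to $0$ near $a_0$. Cut along $\mathcal A$ and glue back, so that an orbit arriving at $(a,t)$ continues from $(a,t+\kappa(a))$. Flow boxes define a smooth structure on the result, for which the flow is smooth. The flux of the invariant density through $\mathcal A$ is $2\mu a\,|da\wedge dt|$. It is preserved by the gluing map, so the new flow still preserves a smooth density.

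Near $\rho=0$ the gluing map is a translation in $t$. Its effect there is to replace $t_0$ by $t_0+\epsilon\kappa_0$, for a fixed sign $\epsilon$. We choose $\kappa_0>0$ such that $t_0+\epsilon\kappa_0\equiv T/2\pmod T$, and we add the core orbit. Doing this at every end, we obtain a smooth volume-preserving flow $\phi$ on a closed connected manifold $M$.

\emph{Hyperbolicity.} At a point of $\mathcal A$, represent a normal vector by a tangent vector $\dot a\,\partial_a+\dot t\,\partial_t$ of $\mathcal A$. Then
\[
q=(\dot a-\mu a\dot t)^2-(\dot a+\mu a\dot t)^2=-4\mu a\,\dot a\,\dot t .
\]
The gluing replaces $\dot t$ by $\dot t+\kappa'(a)\dot a$, so it adds $-4\mu a\,\kappa'(a)\,\dot a^2\geq0$ to $q$. Between two crossings of the annuli, and along the added orbits, Equation~\eqref{eq:growth} holds. The norm $|\cdot|$ jumps only across the annuli, by a bounded factor. By Lemma~\ref{lem:cones} in Appendix~\ref{app:cones}, the flow $\phi$ is Anosov.

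\emph{The invariants.} The manifold $M$ is not orientable, because $f$ reverses the orientation. The added orbits show that neither $E^s$ nor $E^u$ is orientable. So $\phi$ is of type $n$.

Let $N\subset M$ be the complement of the regions $\rho<\rho_0$. Capping its fibers with discs embeds $N$ in a smooth $\Sigma$-bundle over the circle with orientation-reversing monodromy, and the generator of $\phi$ on $N$ extends to a vector field transverse to the fibers. In both closed manifolds, the complement of $N$ is a union of solid tori. Lemma~\ref{lem:basic}(4) and Proposition~\ref{prop:bundle} give $\beta(\phi)\equiv g+1$.
\end{proof}

A volume-preserving Anosov flow on a connected manifold is transitive. So the flows just constructed are transitive, and so are their lifts to connected finite covers.

\subsection{Admissible maps in genus zero and one}

Consider on $\T^2$ the map $F(z)=Az+b$, where
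\[
A=\begin{pmatrix}1&2\\2&3\end{pmatrix},\qquad b=\begin{pmatrix}1/2\\0\end{pmatrix}.
\]
The eigenvalues of $A$ are $\lambda=2+\sqrt5$ and $-\lambda^{-1}$. We take coordinates $(x,y)$ along the eigendirections.

\begin{lemma}\label{lem:maps}
The sphere and the torus both carry an admissible map.
\end{lemma}

\begin{proof}
Since $2b=0$ in $\T^2$, the map $F$ commutes with $z\mapsto-z$. It induces an orientation-reversing map $f_0$ of the sphere $\Sigma_0=\T^2/\pm1$. The cone points of $\Sigma_0$ come from the four $2$-torsion points, and each has one horizontal prong. As $A$ is the identity modulo $2$, the map $F$ acts on these four points as the translation by $b$. So they have period $2$, and $f_0$ is admissible.

Next, $(A+I)b=0$ in $\T^2$, so that $F^2=A^2$. The equation $F^2(z)=-z$ has
\[
\det(A^2+I)=\det\begin{pmatrix}6&8\\8&14\end{pmatrix}=20
\]
solutions, which include the four $2$-torsion points. The other sixteen project to a set of eight regular points of $\Sigma_0$, which is invariant under $f_0$ and fixed pointwise by $f_0^2$. None of them is fixed by $f_0$, because $F(z)=\pm z$ would imply $F^2(z)=z$. They form four orbits of period $2$. At each of these points, $f_0^2$ has derivative $-\mathrm{diag}(\lambda^2,\lambda^{-2})$, so it exchanges the two horizontal prongs.

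Let $B$ be the union of two of these orbits, and let $\Sigma_1$ be the double cover of $\Sigma_0$ branched over the four points of $B$. It is a torus. This cover is determined by $B$, so $f_0$ lifts to an orientation-reversing map $f_1$ of $\Sigma_1$. There are two kinds of cone points on $\Sigma_1$.
\begin{itemize}
\item The eight lifts of the cone points of $\Sigma_0$ have one horizontal prong and even period.
\item The four points above $B$ have four horizontal prongs and period $2$. The map $f_1^2$ rotates these prongs by an odd number of steps, hence permutes them in a single cycle.
\end{itemize}
Thus $f_1$ is admissible.
\end{proof}

By Proposition~\ref{prop:construction}, we get two transitive Anosov flows $\psi_0$ and $\psi_1$ of type $n$, with
\[
\beta(\psi_0)=1,\qquad\beta(\psi_1)=0 .
\]

\subsection{Orienting the stable bundle}

Let $\phi$ be of type $n$, and let $\phi'$ be its lift to the double cover $M'\to M$ on which $E^s$ becomes orientable. The class $w_1(E^u)$ is neither $0$ nor $w_1(E^s)$, so it does not vanish on $M'$. Hence $\phi'$ is of type $s$.

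\begin{proposition}\label{prop:cover}
If $\beta(\phi)=0$, then $\alpha(\phi')=0$.
\end{proposition}

\begin{proof}
Let $Q$ be a closed surface with a $1$-structure $TQ\sim L$. The zero set of a transverse section of $L$ is a spin $1$-manifold. The double cover of $Q$ given by the unit vectors of $L$ is a spin surface, since $L$ is canonically trivial on it. Both constructions also apply to bordisms, so they define homomorphisms
\[
\zeta\colon\Omega_2^{\Pin^+}\to\Omega_1^{\Spin},\qquad\delta\colon\Omega_2^{\Pin^+}\to\Omega_2^{\Spin}.
\]

Now let $Q_\phi\subset M$ be the zero set of a transverse section $\sigma^u$ of $E^u$. Along it we have $TQ_\phi\oplus E^u\cong TM\sim E^s\oplus E^u$, which gives a $1$-structure $TQ_\phi\sim E^s$. If $\sigma^s$ is a generic section of $E^s$, its zero set in $Q_\phi$ is the zero set of $(\sigma^s,\sigma^u)$ in $M$, with the same spin structure. The preimage of $Q_\phi$ in $M'$ is the zero set of the lift of $\sigma^u$, with the spin structure that defines $\alpha(\phi')$. Therefore
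\[
\beta(\phi)=\zeta[Q_\phi],\qquad\alpha(\phi')=\delta[Q_\phi].
\]
Since $\beta(\psi_0)=1$, the homomorphism $\zeta$ is not zero. The group $\Omega_2^{\Pin^+}$ has order two, so $\zeta$ is injective. If $\beta(\phi)=0$, it follows that $[Q_\phi]=0$, and then $\alpha(\phi')=0$.
\end{proof}

\begin{introtheorem}
In each of the types $s$ and $u$, both values of $\alpha$ are taken by smooth transitive Anosov flows. In type $n$, so are both values of $\beta$.
\end{introtheorem}

\begin{proof}
In type $n$, take $\psi_0$ and $\psi_1$. The flow $\psi_1'$ is of type $s$, and $\alpha(\psi_1')=0$ by Proposition~\ref{prop:cover}. The suspension of $-A$ is also of type $s$, and it has $\alpha=1$ by Example~\ref{ex:suspension}. Reversing these two flows gives the examples of type $u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
For the first point, take $\psi_1'$. A suspension of type $s$ has $\alpha=1$, so by Theorem~\ref{thmA} the flow $\psi_1'$ is not almost equivalent to any suspension. By Proposition~\ref{prop:small}, its Birkhoff sections satisfy $\chi(\hat S)<0$. By Theorem~\ref{thmB}, the orientable ones have odd genus, which is then at least $3$.

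For the second point, apply Theorem~\ref{thmB} to $\psi_0$.

For the third point, Theorems~\ref{thmA} and~\ref{thmC} give six classes on non-orientable manifolds. The suspensions of $A^2$ and $-A^2$ represent the two remaining orientation types.
\end{proof}

\begin{remark}
In Proposition~\ref{prop:construction}, each constant $\kappa_0$ can be increased by any positive multiple of $T$. This gives infinitely many filling slopes at each end of the punctured mapping torus. By Thurston's hyperbolization and Dehn filling theorems, the orientation cover of $M$ is hyperbolic when all these constants are large. So the flows in the first two points of Corollary~\ref{corD} can be chosen on manifolds that are finitely covered by hyperbolic ones.
\end{remark}

\appendix

\section{Hyperbolicity from an increasing quadratic form}\label{app:cones}

Proposition~\ref{prop:construction} uses the criterion of Lewowicz~\cite{Lewowicz} with a quadratic form that is not continuous. We check that continuity is not needed. For a vector $w$ in the normal bundle of a flow, we write $w_t$ for its image at time $t$.

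\begin{lemma}\label{lem:cones}
Let $\phi$ be a smooth non-singular flow on a closed $3$-manifold. Suppose that its normal bundle carries a norm $|\cdot|$, within a bounded factor of a continuous norm, and an indefinite quadratic form $q$ with $|q(w)|\leq|w|^2$, both piecewise continuous along the orbits. Suppose that for some $\mu>0$,
\[
q(w_t)-q(w_s)\geq2\mu\int_s^t|w_r|^2\,dr\qquad\text{for all $w$ and all $s\leq t$.}
\]
Then $\phi$ is Anosov.
\end{lemma}

\begin{proof}
By compactness, there is $c>0$ such that $\int_0^1|w_r|^2dr\geq c|w|^2$ for all $w$. If $q(w)\geq0$, then $q(w_1)\geq2\mu c|w|^2$. Since $|w_r|^2\geq q(w_r)$, Gr\"onwall's inequality gives
\[
|w_t|^2\geq q(w_t)\geq2\mu c\,e^{2\mu(t-1)}|w|^2\qquad\text{for }t\geq1 .
\]
In the same way, vectors with $q\leq0$ grow at a uniform exponential rate in the past.

At a given point, the closed cones $\{w: q(w_{-t})\geq0\}$ are nested and contain non-zero vectors. So their intersection over $t\geq0$ contains a non-zero vector $w^u$. By the estimate above, $w^u$ grows exponentially in the future and decays exponentially in the past, with uniform constants. Symmetrically, there is a vector $w^s$ with the opposite behaviour.

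These two vectors form a basis of the normal plane. The line $\R w^u$ is the set of vectors that decay in the past, and $\R w^s$ is the set of vectors that decay in the future. So these lines define an invariant, uniformly hyperbolic splitting of the normal bundle, and such a splitting is automatically continuous. Finally, a non-singular flow on a closed manifold whose normal bundle has such a splitting is Anosov~\cite{Doering}.
\end{proof}

\end{document}
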